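# Characteristic numbers of plane curves: a recursion in every genus and an explicit formula in genus three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Recursions for the characteristic numbers of plane curves of all degrees were known in genus at most two. We prove that such a recursion exists in every genus: the genus $g$ generating series is a rational differential expression in the genus zero series. In genus three we determine all characteristic numbers by an explicit formula. The all-genus result comes from a finite, degree-independent formula for the class of the main component of $\overline M_{g,n}(\mathbb P^r,d)$.

## 1. Results

We work over $\mathbb C$. For $a+b+2c=3d+g-1$, let $N_{d,g}(a,b,c)$ be the number of irreducible plane curves of degree $d$ and geometric genus $g$ that pass through $a$ general points, are tangent to $b$ general lines, and are tangent to $c$ further general lines at prescribed general points. Put
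$$G_g=\sum N_{d,g}(a,b,c)\,q^d\frac{u^av^bw^c}{a!\,b!\,c!},\qquad \delta=q\partial_q .$$

**Previous results.** Genus $0$ is due to Pandharipande [P]. Vakil [V1] gave recursions in genus $1$, also for fixed $j$-invariant, and suggested that one exists in genus $2$. Graber, Kock and Pandharipande [GKP] determined $G_0,G_1,G_2$ by correcting descendant Gromov–Witten invariants. To my knowledge this is the best result covering all degrees and all conditions (see the account in [BBM]).

For $g\ge3$ special cases are known, including point conditions only [CH], smooth quartics [V2], and smooth curves with few tangencies [A]. Curves with fixed complex structure through points were counted in genus $2$ and $3$ by Zinger [Z2].

**New results.** Let $\mathcal R\subset\mathbb Q[q][[u,v,w]]$ be the $\mathbb Q$-algebra generated by $q,u,v,w,G_0$ and all derivatives of $G_0$ under $\delta,\partial_u,\partial_v,\partial_w$. Let $\mathcal K$ be its fraction field.

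**Theorem A.** *For every $g\ge2$ we have $G_g\in\mathcal K$. The same holds for the series counting curves whose normalization is a fixed general curve of genus $g$.*

Thus $Q_gG_g=Q'_g$ for some $Q_g,Q_g'\in\mathcal R$ with $Q_g\neq0$. Comparing coefficients in a graded monomial order gives one recursion for all $N_{d,g}(a,b,c)$. For fixed $g$ it takes polynomially many arithmetic operations in $d$.

For genus three, let $\widetilde G_3$ be the genus $3$ descendant potential of $\mathbb P^2$ evaluated at
$$t(\psi)=t_0+t_1\psi,\qquad t_0=(u+v)H^2,\qquad t_1=vH+(w-\tfrac12v^2)H^2, \tag{1}$$
where $H$ is the hyperplane class. This series is computed by the localization formula of [GP]. With an auxiliary variable $h$, and $[h^2]$ denoting a coefficient, set
$$\sigma=w+\tfrac12v^2,\qquad \beta_k=\frac{(v+\sigma h)^k}{k!},\qquad \hat q=q\,e^{uh+wh^2},\qquad P=2v\delta+(2v^2+2w)\partial_u,$$
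$$\rho(G)=(\delta+2v\partial_u+hP)G,\qquad B(G)=[h^2]\,\hat q^2\beta_6\,\rho(G),\qquad E=\tfrac12[h^2]\,\hat q^2\beta_4,$$
$$\rho_0=\rho(G_0),\qquad \rho_1=(\partial_u-h^2P)G_0,$$
$$\rho_2=\Big(\big(2v+(2v^2+2w)h\big)(\partial_w+h\partial_u+h^2\delta)+(1+2vh)\partial_v+2h(\delta-1)\Big)G_0 .$$

**Theorem B.** *For every $d\ge4$, the coefficient of $q^d$ in $G_3$ equals that in*
$$\begin{aligned}
&\widetilde G_3+\frac{PG_2}{24}-\frac{P^2G_1}{1152}+\frac{P^3G_0}{82944}-B(G_1+E)+\frac{PB(G_0)}{24}\\
&-[h^2]\Big\{9840\,\hat q^3\beta_{10}\rho_0+7528620\,\hat q^4\beta_{12}+\hat q^2\beta_8(\rho_0^2+\rho_1+2\rho_2)-\tfrac12\hat q^2\beta_7(1-\sigma h^2)\rho_0\Big\}.
\end{aligned}$$

There are no genus three plane curves of degree at most $3$, so this determines $G_3$.

Theorem A follows from Theorem C in §3, which expresses the main component of $\overline M_{g,n}(\mathbb P^r,d)$ through virtual classes for all $g$ and $r$. In genus one such a comparison is due to Zinger [Z1]. Reduced invariants have been defined in all genera [CMMP, X], but those papers leave the higher-genus comparison conjectural.

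For $g\geq4$ I prove that the recursion exists but do not compute its coefficients. Likewise, Theorem C does not establish the explicit comparison coefficients conjectured for threefolds.

## 2. The integrand

Put $y=vH+wH^2$. On a family $\pi$ of stable maps to $\mathbb P^2$, let $\omega$ be the class of the relative dualizing sheaf. The point, line and flag conditions have classes $\pi_*H^2$, $\pi_*(H(H+\omega))$ and $\pi_*(H^2\omega)$. Their exponential generating series is
$$\Theta=\exp\pi_*\big((u+v)H^2+y\,\omega\big).$$
By Kleiman transversality, $[q^d]G_g$ is the integral of $\Theta$ over the closure of the locus of birational maps from smooth curves ([V1, Corollary 3], [GKP, §4]).

On pointed spaces define $\Theta_{\log}$ in the same way, using $\omega_{\log}=\omega(\sum p_i)$. It is multiplicative under gluing.

For $x_i\in H^*(\mathbb P^2)[\psi]$ and $\alpha\in H^*(\overline M_{g,n})$, with $\alpha=1$ in the unstable cases, put
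$$\langle\!\langle\alpha;x_1,\dots,x_n\rangle\!\rangle_g=\sum_{d,k}\frac{q^d}{k!}\int_{[\overline M_{g,n+k}(\mathbb P^2,d)]^{\rm vir}}\alpha\prod_{i\le n}x_i(\psi_i)\prod_{j>n}t(\psi_j).$$

**Lemma 1.** *For $d>0$, the coefficient of $q^d$ in this series is*
$$\int_{[\overline M_{g,n}(\mathbb P^2,d)]^{\rm vir}}\alpha\,\Theta_{\log}\prod x_i'(\psi_i),\qquad x'=x+t_0[x/\psi]_+ .$$
*In particular, $[q^d]\widetilde G_3$ is the virtual integral of $\Theta$.*

*Proof.* First forget the points carrying $t_0$. Since $t_0^2=t_0t_1=0$, this produces $\exp\pi_*t_0$ and replaces $x_i$ by $x'_i$.

Write $\kappa(z)=\pi_*(z\,\omega_{\log})$. Forgetting $k$ points carrying $t_1\psi$ produces the sum, over permutations of $k$ letters, of $\prod_{\text{cycles }c}\kappa(t_1^{|c|})$. The exponential generating series is $\exp\kappa(-\log(1-t_1))$. This is $\exp\kappa(y)$, because $t_1=1-e^{-y}$. ∎

## 3. A finite formula for the main component

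### 3.1. Statement

Fix $r\ge1$, $g\ge0$ and $n\ge1$. Put $K=rg$, $T=T_{\mathbb P^r}$ and $\mathfrak g=\mathfrak{gl}_{r+1}$. Let $\mathfrak M$ be the stack of prestable $n$-pointed genus $g$ curves, and let $M=\bigsqcup_d\overline M_{g,n}(\mathbb P^r,d)$. Write $\mathrm{vd}$ for the virtual dimension. A cycle on $M$ means a $\mathbb Q$-cycle in each degree.

For a prestable graph $\Gamma$ with vertices $\nu$, put
$$\mathfrak M_\Gamma=\prod_\nu\mathfrak M_{g_\nu,n_\nu},\qquad \overline M_\Gamma=M\times_{\mathfrak M}\mathfrak M_\Gamma .$$
The stack $\overline M_\Gamma$ is finite over $M$. Each curve $C_\nu$ has $n_\nu\ge1$ *special points*, which carry $\psi$-classes. Let $M_\Gamma\subset\overline M_\Gamma$ be the open part where all $C_\nu$ are smooth. Its complement is the *boundary*.

A *pattern* on $\Gamma$ consists of a division of the vertices into *fixed* and *free* ones, a degree for each fixed vertex, and a positive integer $\theta$ exceeding these degrees. It selects the open and closed part of $\overline M_\Gamma$ where the fixed vertices have the given degrees and the free vertices have arbitrary degrees $d_\nu\ge\theta$.

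This part maps to a proper Deligne–Mumford stack $\Sigma$, independent of the free degrees, which records:

- the stable maps on the fixed vertices;
- the points of $\mathbb P^r$ attached to the edges and legs of $\Gamma$;
- the stabilized curve in $\overline M_{g_\nu,n_\nu}$ for each free $\nu$, this space being a point in the unstable cases.

Let $\Omega\to\Sigma$ be a morphism from an integral projective variety. Then $M_\Omega=\Omega\times_\Sigma\overline M_\Gamma$ is the fibre product of $\Omega$ and $\prod_{\rm free}\overline M_{g_\nu,n_\nu}(\mathbb P^r,d_\nu)$ over the smooth stack
$$\prod_{\rm free}\big(\overline M_{g_\nu,n_\nu}\times(\mathbb P^r)^{n_\nu}\big). \tag{2}$$
Pull back the product of $[\Omega]$ and the virtual classes along the diagonal of (2). This defines $[M_\Omega]^{\rm vir}$. A *standard class* is the pushforward to $M$ of a $\psi$-monomial capped with such a class $[M_\Omega]^{\rm vir}$.

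**Theorem C.** *Let $M^*_d\subset\overline M_{g,n}(\mathbb P^r,d)$ be the closure of the locus of maps with smooth domain. There is a single finite $\mathbb Q$-linear combination of standard classes, with graphs having at most $rg$ edges, whose degree $d$ part is rationally equivalent to $[M_d^*]$ for every $d>2g$.*

From now on graphs have at most $K$ edges, so there are finitely many.

### 3.2. Jet cycles and invariant cycles

Put $\theta(m)=2g+(m+1)(2K+n)$, and take a pattern with $\theta\ge\theta(m)$. Let $J_m$ be the finite type stack parametrizing:

- smooth pointed curves $C_\nu$;
- stable maps of the given degrees on the fixed vertices;
- $m$-jets of maps at the special points of the free vertices.

The values are required to match along the edges.

The restriction map $j:M_\Gamma\to J_m$ is smooth and surjective in each multidegree of the pattern. Indeed, for a line bundle $L$ of degree at least $\theta$ on $C_\nu$, the bundle $L(-(m+1)\sum p_i)$ is globally generated and has no $H^1$. Surjectivity follows by lifting jets to general sections, and smoothness follows from the Euler sequence.

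For an integral closed $Y\subset J_m$, call the closure $Z(Y)$ of $j^{-1}(Y)$ in $\overline M_\Gamma$ a *jet cycle of order $m$*.

An *$m$-correspondence* is a finite type scheme $V$ carrying a family of prestable curves with at most $K$ nodes and two families $f,f'$ of stable maps on it. Both classifying maps $p,p':V\to M$ must be smooth. For every $\Gamma$, we also require the following on each connected component of $V_\Gamma=V\times_{\mathfrak M}\mathfrak M_\Gamma$.

**(a)** On each $C_\nu$, either $f=f'$, or both maps have degree at least $m$ and the same $m$-jets at the special points.

**(b)** Let $S$ be any set of vertices of degree less than $m$, and let $\mathcal I$ be the ideal sheaf $\bigoplus_{\nu\notin S}\mathcal O_{C_\nu}(-\text{special points})$. There is an isomorphism
$$R^1\pi_*(\mathcal I\otimes f^*T)\cong R^1\pi_*(\mathcal I\otimes f'^*T)$$
that commutes with the natural surjections from $\mathfrak g\otimes R^1\pi_*\mathcal I$ and matches obstruction classes.

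Matching obstruction classes means the following. Take a square-zero extension of an affine $V_\Gamma$-scheme. Extend over it the pointed curves $C_\nu$ and the common restriction of $f,f'$ to the subscheme defined by $\mathcal I$. Then the obstruction to extending $f$ goes to the obstruction to extending $f'$.

A cycle $Z$ on $\overline M_\Gamma$, pure-dimensional in each degree, is *invariant* if there is an $m$ such that $p^*Z=p'^*Z$ for all $m$-correspondences. By (a), jet cycles are invariant.

### 3.3. Finite determinacy

The next lemma is the key step. It shows that the local structure of $M$ depends only on the components of small degree and on boundedly many derivatives along the others.

**Lemma 2.** *For every $m$ there is $m'\ge m$ with the following property. For a pattern with $\theta\ge\theta(m')$, let $f_1,f_2\in M_\Gamma$ have the same image in $J_{m'}$; their degrees may differ. Then there is $f_3\in M_\Gamma$ such that each pair $(f_i,f_3)$, $i=1,2$, is the image of a point of $V_\Gamma$ for some $m$-correspondence $V$.*

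*Proof.* Fix $\Gamma$ and its set of free vertices, which we may assume is nonempty. The correspondences will multiply maps by matrices of meromorphic functions that are close to the identity along the fixed components and special points.

**Step 1: choice of $m'$.** The stack of $\Gamma$-curves with smooth $C_\nu$ is quasi-compact. So it suffices to treat the curves over a reduced closed subscheme $B_0$ of one affine smooth chart $B\to\mathfrak M$, the curves over $B_0$ having labelled dual graph $\Gamma$.

We may assume that the family $\mathcal C\to B$ has a relative effective divisor $D_0$ that avoids nodes and markings and, over $B_0$, meets exactly the free components.

The surjections $H^1(\mathcal O((k-1)D_0))\to H^1(\mathcal O(kD_0))$ are eventually bijective, by noetherianity. Hence $\mathcal O(kD_0)$ is globally generated for large $k$. Stein factorization gives a morphism $c:\mathcal C\to\overline{\mathcal C}$ over $B$. It contracts the fibre components disjoint from $D_0$ and is an isomorphism elsewhere, and $D_0$ is ample on $\overline{\mathcal C}$.

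Let $W\subset\mathcal C$ be the closed set formed by the contracted components, nodes and markings of all fibres. Choose a power $\mathfrak b$ of the ideal of $c(W)$ so that:

- $\mathfrak b\mathcal O_{\mathcal C}\subset I_W^{m+1}$;
- $\mathfrak b$ annihilates $R^1c_*\mathcal I$ for each of the finitely many sheaves of the form $\mathcal I$ in (b), for all graphs and all sets $S$, pushed forward to $\mathcal C$.

This is possible because these sheaves $R^1c_*\mathcal I$ are supported on $c(W)$.

Over $B_0$, put $\mathcal J_k=\bigoplus_{\rm free}\mathcal O_{C_\nu}(-k\cdot\text{special points})$. The cokernel of $\mathfrak b\to c_*\mathcal O_{\mathcal C|B_0}$ is supported on $c(W)$, so it is killed by some $\mathfrak b^e$. The image therefore contains $\mathfrak b^ec_*\mathcal J_1$. Since $c$ is finite on the free components, the image contains $c_*\mathcal J_{m'+1}$ for some $m'\ge m$.

Fix this $m'$, which does not depend on any map. On the common domain $C$ of $f_1,f_2$, write $\mathcal J=\mathcal J_{m'+1}$. By the same finiteness, the image of $\mathfrak b\to c_*\mathcal O_C$ contains $c_*\mathcal J$.

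**Step 2: choice of $f_3$.** Write $f_i=(L_i,s_i)$ with $s_i\in H^0(L_i)^{r+1}$. The two maps agree on the subscheme $V(\mathcal J)$. So on this subscheme there is an isomorphism $L_2\cong L_1$ carrying $s_2$ to $s_1$.

For large $k$ this isomorphism extends to a section of $L_1\otimes L_2^{-1}(kD_0)$, whose zero divisor $D_1$ avoids $W$. Put
$$L_3=L_1((k+l)D_0)\cong L_2(D_1+lD_0),\qquad l\gg0 .$$
As sections of $L_3^{r+1}$, $s_1$ and $s_2$ agree on $V(\mathcal J)$. Choose a nowhere vanishing $s_3$ with the same restriction, and let $f_3=(L_3,s_3)$.

It now suffices to join $f=(L,s)$ to $f_3=(L(D),s_3)$. Here $D=D'+lD_0$ for a fixed effective divisor $D'$ avoiding $W$, and $s_3-s\in H^0(\mathcal J\otimes L(D))^{r+1}$. After an étale localization of $B$, extend $D'$ to a relative divisor avoiding $W$. For large $l$, Serre vanishing gives three facts.

1. Every section of $\mathcal J(D)$ on $C$ lifts to $H^0(\overline{\mathcal C},\mathfrak b(D))$.
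2. $H^1(\mathcal C,\mathcal I(D))$ injects into $H^0(R^1c_*\mathcal I\otimes\mathcal O(D))$. Hence every section of $\mathfrak b(D)$ induces the zero map $R^1\pi_*\mathcal I\to R^1\pi_*\mathcal I(D)$. This persists after base change.
3. The map $H^0(\mathcal J(D))^{r+1}\to H^0(\mathcal J\otimes L(D))$ given by $s$ is onto.

**Step 3: the correspondence.** Lift a basis of $H^0(\mathcal J(D))$ to sections $\varphi_1,\dots,\varphi_N$ of $\mathfrak b(D)$. For $\mu\in\mathfrak g^N$, put
$$\gamma=\mathrm{Id}+\sum_i\varphi_i\mu_i ,$$
a matrix of sections of $\mathcal O(D)$. By fact 3, some $\mu$ satisfies $\gamma s=s_3$.

Let $V$ be a small neighbourhood of the resulting point of $\mathfrak g^N\times(B\times_{\mathfrak M}M)$. Let $f=(L,s)$ now denote the universal map, and put $f'=(L(D),\gamma s)$. Near the base point $f'$ is a stable map. The projection $p$ is smooth.

We have $\gamma=\mathrm{Id}$ on $W$, and $W$ meets every component of every fibre. So the Euler sequences give
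$$0\to f^*T\xrightarrow{d\gamma}f'^*T\to\mathcal T\to0,\qquad \mathcal T=\operatorname{coker}\big(\gamma:L^{r+1}\to L(D)^{r+1}\big),$$
where $\mathcal T$ is finite and flat over $V$ and supported away from $W$.

On $C$ we have $H^1(\mathcal J\otimes L)=0$, because $\theta\ge\theta(m')$. Hence $H^0(\mathcal J\otimes L(D))^{r+1}\to H^0(\mathcal T)$ is onto. By fact 3 and Nakayama's lemma, after shrinking $V$,
$$\text{the sections }\varphi_i\,\xi s\ \ (\xi\in\mathfrak g)\text{ generate }\pi_*\mathcal T. \tag{3}$$

**Step 4: $p'$ is smooth.** Take a small extension of Artin rings with kernel $I$, a point of $V$ over the smaller ring centred at the base point, and an extension of $f'$ to the larger ring. Extend the point of $\mathfrak g^N\times B$, using smoothness over $\mathfrak M$. Extend $f$ locally on the curve to maps $\tilde f$.

The differences $\gamma\tilde f-f'$ define an element of $H^0(\mathcal T)\otimes I$ that is independent of the choices of $\tilde f$. By (3), we can change $\mu$ by an element of $\mathfrak g^N\otimes I$ to make it zero. We can then choose the $\tilde f$ with $\gamma\tilde f=f'$. These are unique because $d\gamma$ is injective, so they glue. Thus $p'$ is smooth at the base point, and we shrink $V$ accordingly.

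**Step 5: conditions (a) and (b).** Consider any graph. A curve $C_\nu$ missing $D_0$ lies in $W$, so $\gamma=\mathrm{Id}$ on it. This holds scheme-theoretically, since the universal $C_\nu$ over the corresponding base change of $B$ is reduced.

At the base point, a curve $C_\nu$ meeting $D_0$ has degree at least $m$ for both maps. This remains true after shrinking $V$. The $m$-jets agree because $\mathfrak b\mathcal O_{\mathcal C}\subset I_W^{m+1}$. This proves (a).

In (b), the subscheme defined by $\mathcal I$ lies in $W$. So the sections in (3) are sections of $\mathcal I\otimes f'^*T$. The long exact sequence then shows that $d\gamma$ induces an isomorphism on $R^1\pi_*(\mathcal I\otimes-)$.

In a lifting problem, $\gamma$ extends because $\mathfrak g^N\times B\to\mathfrak M$ is smooth. The extension is the identity on the subscheme defined by $\mathcal I$, and it carries local extensions of $f$ to local extensions of $f'$. So the Čech obstruction cocycles match.

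Finally, for $\xi\in\mathfrak g$,
$$\gamma\xi s-\xi\gamma s=\sum_i\varphi_i[\mu_i,\xi]s .$$
By fact 2, this section induces the zero map on $R^1\pi_*\mathcal I$. So the isomorphism commutes with the surjections from $\mathfrak g\otimes R^1\pi_*\mathcal I$. ∎

### 3.4. Three reductions

**Lemma 3.** *Modulo cycles supported on curves with more than $K$ nodes, an invariant cycle $Z$ on $\overline M_\Gamma$ is a finite combination of pushforwards of jet cycles for degenerations $\Gamma'$ of $\Gamma$, possibly including $\Gamma$. If $Z$ is supported on the boundary, every $\Gamma'$ has more edges than $\Gamma$.*

*Proof.* Sort the components of $Z$ by the stratum containing their generic point. Each part is invariant, because $p$ and $p'$ are smooth morphisms over $\mathfrak M$. Pull one part back along the finite étale map from $M_{\Gamma'}$ to its stratum.

Let $m$ witness invariance, and take $m'$ from Lemma 2. Divide $M_{\Gamma'}$ into the finitely many patterns with $\theta=\theta(m')$. In one pattern, let $Z_k$ be the union of the components with coefficient $k\neq0$.

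Smooth pullback preserves coefficients. So by Lemma 2, $Z_k$ is a union of fibres of $j$, taken across all multidegrees. Since $j$ is smooth and surjective in each multidegree, $Z_k=j^{-1}(Y_k)$ for a closed $Y_k\subset J_{m'}$, and only finitely many $k$ occur. Take closures and divide by the degree of the étale map. ∎

**Lemma 4.** *A jet cycle is rationally equivalent on $\overline M_\Gamma$ to a finite combination of $\psi$-monomials capped with jet cycles of order $0$ or with invariant cycles supported on the boundary.*

*Proof.* Let $Y\subset J_m$ be integral. We use noetherian induction on the closure $Y_0$ of its image in $J_0$.

Choose an affine chart of $\mathbb P^r$ containing the images of all special points at the generic point of $Y_0$. Let $U\subset J_0$ be the corresponding open set. Adding one Taylor coefficient of one coordinate at a time gives a tower
$$U=E_0\leftarrow E_1\leftarrow\dots\leftarrow E_N=J_m|_U .$$
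Each step is a torsor under a tensor power of a cotangent line at a special point.

We use a second induction on the least $i$ such that $Y|_U$ is the preimage of some $Y_i\subset E_i$. If $i=0$, then $Z(Y)$ has order $0$.

Otherwise let $Y_{i-1}$ be the closure of the image of $Y_i$, and let $Y'\subset J_m$ be the closure of its preimage. Then $Y_i$ is a horizontal divisor, of some degree $e$, in a torsor over $Y_{i-1}$ under a line bundle $\mathbb L$. Let $z_1,\dots,z_e$ be its points in a general fibre. The expression $\prod_a(z-z_a)$ defines a rational section $\varsigma$ of $\mathbb L^e$ on $Y'$. Its divisor is $Y$ plus components that are pulled back from $E_{i-1}$ or lie over $Y_0\setminus U$.

Pulling back to $Z(Y')$ gives
$$e\,c_1(\mathbb L)\cap Z(Y')=Z(Y)+(\text{jet cycles earlier in the induction})+Z_\partial ,$$
where $Z_\partial$ is the boundary part of $\operatorname{div}(j^*\varsigma)$.

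By (a), $jp=jp'$ for correspondences of high enough level. Closures and divisors commute with smooth pullback, so $Z_\partial$ is invariant. Also $c_1(\mathbb L)$ is a multiple of a $\psi$-class, and $Y'$ is earlier in the induction. ∎

**Lemma 5.** *A jet cycle $Z(Y)$ of order $0$ is rationally equivalent on $\overline M_\Gamma$ to a rational multiple of the pushforward of some $[M_\Omega]^{\rm vir}$, plus an invariant cycle supported on the boundary.*

*Proof.* The stack $J_0$ is a gerbe over an open part of $\Sigma$. So $Y$ is the preimage of an integral substack. Let $\Omega$ be an integral projective variety finite and surjective over the closure of this substack. The preimage $M_\Omega^\circ$ of $M_\Gamma$ is smooth over $\Omega$, and its closure pushes forward to a positive multiple of $Z(Y)$.

Take $S$ to be the set of fixed vertices. By functoriality [BF, §7], $[M_\Omega]^{\rm vir}$ is the virtual class defined by $R\pi_*(\mathcal I\otimes f^*T)$ relative to the pure-dimensional stack
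$$\mathfrak B=\Omega\times_{\prod_{\rm free}\overline M_{g_\nu,n_\nu}}\prod_{\rm free}\mathfrak M_{g_\nu,n_\nu}.$$
The obstruction sheaf is a quotient of the vector bundle $\mathcal E=\mathfrak g\otimes R^1\pi_*\mathcal I$. This bundle is pulled back from $\Omega$, since $R^1\pi_*\mathcal I$ is dual to the sum of the bundles $\pi_*\omega_{\log}$ of the free vertices.

We use the obstruction cone of [B, Propositions 2.2 and 2.6]; the proofs apply unchanged over $\mathfrak B$. The coarse sheaf of the intrinsic normal cone is a subsheaf of the obstruction sheaf. Its preimage is a closed cone $\mathfrak C\subset\mathcal E$, and $[M_\Omega]^{\rm vir}=0^![\mathfrak C]$.

This cone commutes with smooth pullback. It is determined by the surjection from $\mathcal E$ and by the obstruction classes. Indeed, for a local embedding in a smooth $\mathfrak B$-scheme with ideal $I$, the map from the normal sheaf to the obstruction sheaf is the obstruction class of the extension defined by $I^2$.

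For a correspondence of level $m\ge\theta$, condition (a) identifies the two pullbacks of $M_\Omega$. Condition (b) then identifies the two pullbacks of $\mathfrak C$.

The obstruction sheaf vanishes on $M_\Omega^\circ$. Therefore
$$[M_\Omega]^{\rm vir}=[\overline{M_\Omega^\circ}]+0^![\mathfrak C_\partial],$$
where $\mathfrak C_\partial$ is the part of the cycle $[\mathfrak C]$ lying over the boundary.

It remains to represent the pushforward of $0^![\mathfrak C_\partial]$ by an invariant cycle. By [F, Proposition 3.3] and the splitting principle, this class is obtained as follows.

- Take the closure in $\mathbb P(\mathcal E\oplus\mathcal O)$ and pull back to the full flag bundle.
- Cap with a fixed polynomial in divisor classes from the flag bundle over $\Omega$.
- Push forward.

The flag bundle over $\Omega$ is one projective variety, so we may express these divisor classes by very ample ones. Only countably many components occur over all degrees. Very general divisors therefore meet all of them properly. With these divisors fixed, each operation is an operation on cycles that commutes with smooth base change. The result is invariant. ∎

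### 3.5. Proof of Theorem C

For any stable map, $r$ general vector fields give a map $\mathcal O_C^r\to f^*T$ with finite cokernel. So $h^1(f^*T)\le rg$, and the locus of maps with $k$ nodes has dimension at most $\mathrm{vd}-k+rg$. Hence a class of dimension $\mathrm{vd}$ supported on curves with more than $K$ nodes is zero.

Consider a class of dimension $\mathrm{vd}$ that is the pushforward of a $\psi$-monomial capped with a jet cycle for $\Gamma$. Apply Lemmas 4, 5 and 3 in turn. They express it as a finite combination of standard classes and classes of the same kind for graphs with more edges. By descending induction on the number of edges, it is a finite combination of standard classes.

For $d\ge\theta(0)$, the cycle $[M^*_d]$ is the jet cycle $Z(J_0)$ of the one-vertex graph. Each of the finitely many remaining degrees is accounted for by standard classes with one fixed vertex. ∎

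## 4. Proof of Theorem A

Take $r=2$ and $n=1$. For large $d$ the general map in $M_d^*$ is birational, so
$$(2g-2)\,[q^d]G_g=\int_{M_d^*}\psi_1\,e^{-\mathrm{ev}_1^*y}\,\Theta_{\log}.$$
The other degrees contribute a polynomial in $q,u,v,w$. For fixed complex structure, also insert the class of a general point of $\overline M_g$. On each $M_\Omega$ this class is pulled back from $\Omega$.

Substitute Theorem C, and use the Künneth decomposition of the diagonal of (2). Each integral over $\Omega$ is a polynomial in $u,v,w$. The substitution $x\mapsto x'$ of Lemma 1 is invertible over $\mathbb Q[u,v]$. So each free vertex contributes a $\mathbb Q[u,v,w]$-combination of series $\langle\!\langle\alpha;x_1,\dots,x_n\rangle\!\rangle_{g'}$, up to a polynomial from degrees below $\theta$.

It remains to show that all these series, for $n\ge1$, lie in $\mathcal K$. This uses standard Gromov–Witten theory.

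**Genus zero, with at most one $\psi$ at each point.** By Lemma 1, $G_0$ is the genus zero potential at (1). Its derivatives in $u,v,w$ produce the insertions $H^2$, $H\psi$ and $H^2\psi$. The string, divisor and dilaton equations remove the insertions $1$, $H$ and $\psi$. So all these series lie in $\mathcal R$.

**Two-point series.** By [DW], the genus zero two-point series at $t$ equal those at a point $\tau$ of the small phase space, defined by $(\tau,a)=\langle\!\langle1,a\rangle\!\rangle_0$. Define $S(z)=\sum S_kz^{-k}$ by $S_0=1$ and $(S_ka,b)=\langle\!\langle a\psi^{k-1},b\rangle\!\rangle_0$. The string equation gives $\tau=t_0+S_1t_1$.

Let $\mathcal U$ be quantum multiplication by the Euler field at $\tau$, and let $\mu=\operatorname{diag}(-1,0,1)$. The homogeneity equation is
$$kS_k+S_k\mu-\mu S_k=\mathcal US_{k-1}-S_{k-1}(3H\cup).$$
The matrices $S_1,S_2$ have entries in $\mathcal R$. The case $k=1$ shows the same for $\mathcal U$. For $k\ge3$ the operator $k-\operatorname{ad}\mu$ is invertible, so every $S_k$ has entries in $\mathcal R$.

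All two-point series are coefficients of $\big((S(z)a,S(z')b)-(a,b)\big)/(z+z')$. The one-point series follow from the dilaton equation. This settles the unstable cases.

**Stable cases.** At $u=v=w=0$, the operator $\mathcal U$ is multiplication by $3H$ with $H^3=q$. So $\mathcal U$ has distinct eigenvalues. The quantum algebra is therefore semisimple, generated by the Euler field, and defined over $\mathcal K$.

By the descendant–ancestor relation [KM, Gi], our series is obtained from the Gromov–Witten classes at $\tau$ as follows. Insert $[Sx_i]_+$ at the given points, and insert
$$[St]_+-\tau=t_1\psi$$
at any number of further points.

By the Givental–Teleman theorem [Gi, T], the classes at $\tau$ are sums over stable graphs built from the quantum Frobenius algebra and a series $R(z)=1+R_1z+\cdots$. This series is the unique solution of $[R_{k+1},\mathcal U]=(k+\mu)R_k$. By uniqueness it is Galois invariant, hence defined over $\mathcal K$.

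Together with our further insertions, the translation at the vertices is $\psi\big(1-R^{-1}(\psi)(1-t_1)\big)$. Its linear term is $t_1\psi$. The dilaton equation sums this term into the quantum power $(1-t_1)^{*(2-2g_\nu-n_\nu)}$ at each vertex, which is defined over $\mathcal K$.

The remaining translation is divisible by $\psi^2$, so only finitely many terms survive for dimension reasons. Each lies in $\mathcal K$. ∎

## 5. Proof of Theorem B

We follow the strategy of [GKP] and subtract the degenerate contributions from $\widetilde G_3$. The new feature in genus three is a family whose degenerate solutions move in the plane, along which the moduli space has an embedded component.

Let $M=\overline M_3(\mathbb P^2,d)$ with $d\ge4$, so that $\mathrm{vd}=3d+2$.

### 5.1. Which maps contribute

Let $\mathbb F$ be the threefold of flags $x\in\ell$. To a map $f$ associate the curve $\Lambda(f)\subset\mathbb F$ formed by:

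- the conormal curves of the image components;
- the pencils of lines through the images of nodes, ramification points and contracted components.

The three classes in §2 are localized on the maps for which $\Lambda(f)$ meets, respectively, the flags at a given point, the flags on a given line, or a given flag.

Call a set of maps *negligible* if its curves $\Lambda(f)$ depend on fewer than $\mathrm{vd}$ parameters. By a dimension count, general conditions have no solution in such a set. So a class of dimension $\mathrm{vd}$ supported on a closed negligible set pairs to zero with $\Theta$.

Let $C_1,\dots,C_N$ be the normalized noncontracted components of a map, of genera $g_i$ and degrees $d_i$. A *junction* is a connected component of the union of the nodes and contracted components. Say it has arithmetic genus $\gamma$ and meets $n$ branches of the $C_i$; an isolated node has $(\gamma,n)=(0,2)$. Then
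$$\mathrm{vd}=\sum_i(3d_i+g_i-1)+\sum_{\rm junctions}(\gamma+n-1).$$

The component $C_i$ supplies at most $3d_i+g_i-1+x_i$ parameters, where $x_i=0$ if it maps birationally. Suppose instead that it covers a curve of degree $e$ and geometric genus $g'$, with degree $k\ge2$ and total ramification $b$. Put $m=3e+g'-1$. It supplies at most $m+b$ parameters, and $3d_i+g_i-1=km+b/2$. So we may take
$$x_i=b/2-(k-1)m .$$
If $e\ge2$, then $m\ge5$ and $b/2\le k+2$, so $x_i<0$. If $e=1$, call the component *of type $(g_i,k)$*; then $x_i=g_i-k+1$. The only positive values are $1,1,2$, for the types $(2,2),(3,3),(3,2)$. At most one component has one of these types.

A junction supplies at most one parameter, and none if it maps to a singular point of $f(C)$. Suppose the $C_i$ have $N'$ distinct images. Coincident images lose at least $2(N-N')$ parameters. The junctions connecting different images lose at least $N'-1$. So the number of parameters exceeds $\mathrm{vd}$ by at most
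$$\sum x_i-(N-1)-(N-N').$$

If this is nonnegative and $N>N'$, the map consists of a $(3,2)$ cover and a copy of the same line. Then $d=3$, which is excluded. So $N=N'\le3$.

A junction not connecting different images causes a further loss, unless it is a contracted elliptic tail or a node joining two points of one multiple cover. A junction joining three distinct images also causes a further loss, since the images must be concurrent.

Hence, outside a negligible set, only the following families occur. Unless stated otherwise, attached curves are birational onto their images and are attached at one node.

1. A birational map of genus $3-j$ with $j$ contracted elliptic tails, $0\le j\le3$.
2. Type $(2,2)$ with a genus one curve attached, either birational or of type $(1,2)$.
3. Type $(2,2)$ with a rational curve attached, and one contracted elliptic tail anywhere.
4. Type $(3,3)$ with a rational curve attached.
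5. Type $(3,4)$ alone.
6. Type $(3,2)$ with two rational curves attached.
7. Type $(3,2)$ with one rational curve attached. We include the degenerations in which the cover acquires a node, or the rational curve breaks or becomes a double line.

In families 1–6 the curves $\Lambda(f)$ depend on $\mathrm{vd}$ parameters. So only their general members matter, with arbitrary moduli on the contracted elliptic tails. Family 7 has dimension $\mathrm{vd}+1$.

### 5.2. The virtual class on families 1–6

By Serre duality, the dual of the obstruction space of $M$ at $f$ is
$$\{\eta\in H^0(f^*\Omega_{\mathbb P^2}\otimes\omega_C):\ df(\eta)=0\text{ in }\Omega_C\otimes\omega_C\}. \tag{4}$$

On an immersed component with $k$ nodes, $\eta$ is a section of a line bundle of degree $k-3d_i$. This degree is negative in our list, so $\eta$ vanishes there. It also vanishes on an attached curve of type $(1,2)$, by degree, and on any genus zero tail, by convexity of $\mathbb P^2$.

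At a node where $\eta$ vanishes on one branch, $\eta$ has no pole on the other branch. The torsion part of the equation $df(\eta)=0$ says that its value there annihilates the derivative of $f$ along the first branch.

Consequently a cover $C_1$ of a line $\ell$, with curves attached transversally at points $p_i$, contributes
$$H^0\big(C_1,N_\ell^\vee\otimes\omega_{C_1}(-\textstyle\sum p_i)\big).$$
Before the $p_i$ are imposed, this space has dimension $1,1,0,2$ for general covers of types $(2,2),(3,3),(3,4),(3,2)$. So it vanishes in families 2–6.

A contracted elliptic tail contributes one dimension. Its obstruction line is the dual Hodge line tensored with the normal line of the adjacent branch.

Thus, along the general members of families 1–6, the obstruction space has dimension $j$, the number of contracted elliptic tails. The family has dimension $\mathrm{vd}+j$, so it is a smooth open part of $M$.

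The class $\Theta$ is pulled back from the space that forgets the moduli of these tails. So each family counts with weight $(-\int_{\overline M_{1,1}}\lambda_1)^j=(-1/24)^j$.

### 5.3. The virtual class on family 7

Let $\overline X$ parametrize:

- a line $\ell$ and a double cover $C_1\to\ell$ with an arbitrary branch divisor of degree $8$;
- a point $p\in C_1$;
- a one-pointed genus zero stable map $R$ of degree $d-2$, attached at $p$.

Let $c$ be the derivative of $R$ at $p$ in the direction normal to $\ell$. The whole derivative of $R$ at $p$ vanishes only in codimension two. So $Z=\{c=0\}$ is a generically reduced divisor.

Remove a closed set of codimension at least two to obtain $X^\circ\subset\overline X$ with these properties:

- $C_1$ has at worst one node, and that node is not $p$;
- $Z$ is smooth, and along $Z$ both curves are smooth, $p$ is not a Weierstrass point, and $R$ is simply tangent to $\ell$ at $p$.

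The removed set has dimension less than $\mathrm{vd}$, so it is negligible.

Let $L=f^*\mathcal O(1)|_{C_1}$. The space $H^0(N_\ell^\vee\otimes\omega_{C_1})\cong H^0(L)$ is a base-point-free pencil. Define a line bundle $\mathcal N$ on $X^\circ$ by
$$\mathcal N^\vee=H^0(C_1,N_\ell^\vee\otimes\omega_{C_1}(-p)).$$

**Lemma 6.** *The set $X^\circ$ is open in $M$, and the virtual class restricts to $c_1(\mathcal N)\cap[X^\circ]+2[Z]$.*

*Proof.* The stack $X^\circ$ is smooth, and it is locally the substack of $M$ on which the node $p$ persists. Apply (4) in families. It presents the obstruction sheaf on $X^\circ$ as the cokernel of a map from a line bundle to the rank two bundle $H^1(C_1,N_\ell)$. This map is $c$ times the nowhere vanishing map dual to evaluation at $p$. So off $Z$, the stack $M$ is smooth with obstruction bundle $\mathcal N$.

At a point of $Z$, the stack $M$ is cut out by two equations in a smooth germ whose dimension, $\mathrm{vd}+2$, is that of the tangent space of $M$. The smoothing parameter $t$ of the node is a coordinate, and $X^\circ=\{t=0\}$. By the presentation just given, we may extend $c$ to a coordinate and choose the equations to be
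$$tc=0,\qquad t^2\chi=0$$
for some function $\chi$.

We claim that $\chi$ is a unit. Otherwise there is a deformation over $\mathbb C[t]/t^3$ with local equation $xz=t$ at the node, where $x$ is a coordinate on $C_1$ and $z$ is one on $R$. Write the map as $(s_0,s_1,s_2)$, with $\ell=\{s_2=0\}$ and $s_0(p)\ne0$. Near the node,
$$s_2/s_0=\sum_{i\ge0}a_i(t)x^i+\sum_{i\ge1}b_i(t)z^i,\qquad a_i(0)=b_1(0)=0,\quad b_2(0)\ne0 .$$

On $C_1\setminus p$, the reduction of $s_2/t$ modulo $t$ is a section of $L$. It is regular at $p$, because $b_1(0)=0$. So it is a linear combination of $s_0$ and $s_1$. Subtract $t$ times this combination from $s_2$.

Now the reduction of $s_2/t^2$ is a section of $L$ on $C_1\setminus p$ with a pole of order exactly two at $p$. This is impossible: $p$ is not a Weierstrass point, so $h^0(L(2p))=2=h^0(L)$. The claim follows.

The ideal of $M$ is therefore $(tc,t^2)$. In fibre coordinates $e_1,e_2$, its normal cone has the one further equation $te_1=ce_2$. The cone has two components:

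- $\{t=e_2=0\}$, with multiplicity one, which is the line subbundle with quotient $\mathcal N$;
- $\{t=c=0\}$, with multiplicity two, which is the whole bundle over $Z$.

Intersecting with the zero section gives the stated class. ∎

The complement of the open sets described in §5.2 and Lemma 6 is closed and negligible. By excision, these open sets determine $\int_{[M]^{\rm vir}}\Theta$.

### 5.4. Evaluation

Let $h$ be the hyperplane class of the dual plane, and let $\varpi$ be the projection from $\mathbb F$ to it. Then
$$\varpi_*1=0,\qquad\varpi_*H=1,\qquad\varpi_*H^2=h,\qquad\omega_\varpi=h-2H,\qquad c_1(N_\ell)=H+h .$$
For the family of lines this gives $q\Theta=\hat q$.

By Riemann–Hurwitz, applied on the space of admissible covers, a $k$-fold cover of a line with branch points $x_i$ has $q^k\Theta=\hat q^k\prod e^{y(x_i)}$. We have $\varpi_*e^y=v+\sigma h$. So covers with $b$ branch points push forward to the dual plane as $\hat q^k\beta_b$ times the Hurwitz number. The classical Hurwitz numbers needed, weighted by automorphisms, are
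$$\tfrac12\ \ (k=2),\qquad \frac{3^9-3}6=3280\ \ (\text{type }(3,3)),\qquad \frac{255(3^{10}-1)}2=7528620\ \ (\text{type }(3,4)).$$
In particular, type $(1,2)$ has generating series $E$.

Each node multiplies $\Theta$ by $e^{2y}$. Since $\pi_*e^{2y}=2vd+(2v^2+2w)\pi_*H^2$, attaching $j$ contracted elliptic tails applies the operator $(-P/24)^j/j!$.

A one-pointed family with generating series $G$ pushes forward to $\mathbb P^2$ as $\partial_uG+H\delta G$. Attaching it to a $k$-fold cover of a line therefore multiplies by
$$k\,\varpi_*\big(e^{2y}(\partial_uG+H\delta G)\big)=k\,\rho(G).$$

Families 1–6 thus contribute as follows.

| Family | Contribution to $\widetilde G_3$ |
|---|---|
| 1 | $\sum_{j=0}^3(-P/24)^jG_{3-j}/j!$ |
| 2 | $B(G_1+E)$ |
| 3 | $-PB(G_0)/24$ |
| 4 | $9840\,[h^2]\,\hat q^3\beta_{10}\rho_0$ |
| 5 | $7528620\,[h^2]\,\hat q^4\beta_{12}$ |
| 6 | $[h^2]\,\hat q^2\beta_8\rho_0^2$ |

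For family 7 we may integrate on $\overline X$, because the localized conditions extend to $\overline X$ and have no solutions outside $X^\circ$.

**The term $c_1(\mathcal N)$.** Order the branch points. The diagonal of the universal line has class $H+H_i-h$. So the branch divisor has class $8H+\zeta$, where $\zeta=\sum_{i=1}^8(H_i-h)$.

It follows that $N_\ell^\vee\otimes\omega_{C_1}$ has class $H+\zeta/2$, and its rank two bundle of sections has first Chern class $h+\zeta$. Taking the kernel of evaluation at $p$ and dualizing gives
$$c_1(\mathcal N)=H-h-\zeta/2,$$
with $H$ evaluated at $p$. Direct expansion gives
$$\varpi_*\big((H-h)e^{2y}(\partial_uG_0+H\delta G_0)\big)=\rho_1,\qquad \varpi_*\big((H-h)e^y\big)=1-\sigma h^2 .$$
So this term contributes
$$[h^2]\,\hat q^2\big(\beta_8\rho_1-\tfrac12\beta_7(1-\sigma h^2)\rho_0\big).$$

**The term $2[Z]$.** The divisor $Z$ has class $\psi+H+h$, where $\psi$ is the cotangent class of $R$ at $p$. For one-pointed rational curves, $\psi\Theta$ pushes forward to $\mathbb P^2$ as $\big(\partial_w+H(\partial_v-\partial_u)-2H^2\big)G_0$.

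Using $Hh=H^2+h^2$, rational curves with a tangent flag therefore push forward to $\mathbb F$ as
$$\big(\partial_w+H\partial_v+h\partial_u+h^2\delta+2H^2(\delta-1)\big)G_0 .$$
Multiplying by $e^{2y}$ and applying $\varpi_*$ gives $\rho_2$. So $2[Z]$ contributes $2[h^2]\,\hat q^2\beta_8\rho_2$.

In each degree $d\ge4$, all these contributions sum to $\widetilde G_3$. Solving for $G_3$ gives Theorem B. ∎

### 5.5. A numerical check

This check is not part of the proof. Take eleven general lines through a point $o$. Count the quartics avoiding $o$ and tangent to these lines, modulo the three-dimensional group preserving every line through $o$. The known answer is Zeuthen's $451440=120\cdot3762$ (see [V3]).

Let $\mathrm{br}$ be the class fixing one branch point. By the Porteous and Grothendieck–Riemann–Roch formulas, the corresponding virtual count is
$$\int_{[\overline M_3(\mathbb P^1,4)]^{\rm vir}}(\tfrac12\mathrm{br}-\lambda_1)\,\mathrm{br}^{11}=3764310-(3088800+757680)=-82170 .$$
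The two terms in parentheses come from admissible covers and from contracted elliptic tails.

In this setting, family 1 with $j=1$ contributes $-757680$, family 2 contributes $4620$, and family 4 contributes $216480$. Family 7 consists of $990$ projective lines, on each of which the obstruction line bundle and $Z$ both have degree one. The other degenerate families have no solutions. With the multiplicity $2$ of Lemma 6 we obtain
$$-82170+757680-4620-216480-990\,(1+2)=451440 .$$
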